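\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\M}{\operatorname{M}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dent}{\operatorname{dent}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\TT}{\mathbb T}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\begin{document}

\title[Lozenge tilings with mobile gaps]{Lozenge tilings with mobile gaps and the melting of the arctic circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciucu and Fischer counted the lozenge tilings of a hexagon with arbitrary unit triangles removed along its boundary. We let the removed triangles lie anywhere and sum over their positions, which is the monomer--dimer problem. For every lattice polygon, and a number of gaps proportional to the perimeter, we obtain a variational formula for the growth rate. Almost all gaps stay near the boundary as long as their number is below one third of the perimeter, and this threshold is sharp. For the regular hexagon we solve the problem explicitly. The arctic circle is replaced by a family of convex curves, and the frozen corners disappear exactly at the threshold. As an application we find the decay rates of the exponentially small singular values of the Kasteleyn matrix and zeros of the matching polynomial.
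\end{abstract}

\maketitle

\section{Introduction}

By MacMahon's formula for boxed plane partitions \cite{MacM}, the regular hexagon of side $n$ on the triangular lattice has
\begin{equation}\label{macmahon}
\exp\left(\left(\tfrac92\log3-6\log2\right)n^2+o(n^2)\right)
\end{equation}
lozenge tilings. Cohn, Larsen and Propp \cite{CLP} showed that a typical one is frozen outside the inscribed circle. The theory of such limit shapes for general regions is due to Cohn, Kenyon and Propp \cite{CKP} and to Kenyon and Okounkov \cite{KO}.

Many later results concern regions from which unit triangles have been removed. When these lie along the boundary there are exact formulas. Following Eisenk\"olbl \cite{Eis} and Ciucu \cite{gk}, Ciucu and Fischer \cite{CF} gave Pfaffian expressions for a hexagon with an arbitrary set of such dents. Giuliani, Jauslin and Lieb \cite{GJL} expressed the sum over all sets of dents as a Pfaffian. Limit shapes for hexagons cut along a free side were found in \cite{DR,Pan}.

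Gaps in the interior are much harder, and summing over their positions is \#P-complete for planar graphs in general \cite{Jer}. For a fixed number of gaps, Ciucu \cite{elec} discovered a parallel with electrostatics. On its basis Ciucu and Krattenthaler \cite{CK} argued heuristically that gaps should be drawn to the boundary and turn into dents. They went on to study the effect of a fixed number of dents, using \cite{CF} in the case of the hexagon.

In this paper we prove that gaps do turn into dents. We use this to treat the case when the gaps move freely and are numerous enough to change both \eqref{macmahon} and the arctic circle.

\section{Statement of main results}

A \emph{region} is a finite union of unit triangles, and a \emph{polygon} is a region bounded by a simple closed curve. We write $\M(R)$ for the number of lozenge tilings of a region $R$. A \emph{packing} of $R$ is a set of non-overlapping lozenges in $R$, and the unit triangles it leaves uncovered are its \emph{gaps}. A \emph{dent} is a unit triangle of $R$ together with one of its edges on $\partial R$; the members of a set of dents are required to use distinct triangles. Put
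\[
\M_N(R)=\sum_{|U|=N}\M(R\setminus U),\qquad
\D_N(R)=\sum_{|V|\le N}\M(R\setminus V),
\]
where $U$ runs over sets of unit triangles of $R$ and $V$ over sets of dents. Thus $\M_N(R)$ counts packings with $N$ gaps. When $R$ is a hexagon, the summands of $\D_N(R)$ are the numbers computed in \cite{CF}.

Let $\om=e^{2\pi i/3}$. Identify the plane with $\mathbb C$ so that the outward normals of an up-pointing triangle are $1,\om,\om^2$. A lozenge has \emph{type} $j\in\mathbb Z/3$ if its short diagonal is parallel to $i\om^j$. We denote by $dA$ the area measure that gives a lozenge area $1$.

Fix a polygon $P$ of perimeter $L$. For a Lipschitz function $h$ on $P$, let $p_j(h)$ be $1/3$ plus the derivative of $h$ in the direction $i\om^j$. Call $h$ \emph{admissible} if $p(h)=(p_0,p_1,p_2)$ lies almost everywhere in the simplex $\Sigma=\{p_j\ge0,\ \sum p_j=1\}$. On $\partial P$, let $\chi=1$ where the outward normal is one of the $\om^j$, and $\chi=-1$ elsewhere. Set $\rho(h)=1/3+\chi h'$, where $h'$ is the counterclockwise derivative along $\partial P$. Define
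\[
\sigma(p)=-\frac1\pi\sum_{j}\int_0^{\pi p_j}\log(2\sin t)\,dt,
\]
\[
\Ent(h)=\int_P\sigma(p(h))\,dA,\qquad \dent(h)=\int_{\partial P}\rho(h).
\]
Note that $\dent(h)$ is $L/3$ plus a linear combination of the values of $h$ at the corners.

Let $V$ be a set of dents of the dilated polygon $nP$. Given a tiling of $nP\setminus V$, mark the short diagonals of the lozenges and the edges of the dents. The \emph{height function} $h_n$ changes along an edge of direction $i\om^j$ by $2/3$ if the edge is marked and by $-1/3$ otherwise. We extend it linearly to the unit triangles. The rescaled function $h_n(nx)/n$ is admissible, and the value of $\dent$ on it is $|V|/n$. Up to a constant, its boundary values depend only on $V$.

We will use two known results. The first is the variational principle, whose lozenge version is also presented in \cite{Gor}.

\begin{prop}\cite{CKP}\label{ckp}
The function $\sigma$ is concave on $\Sigma$, strictly concave in the interior, and zero on the boundary. The functional $\Ent$ is upper semicontinuous for uniform convergence. If $\M(nP\setminus V_n)>0$ and the rescaled boundary heights of $V_n$ converge uniformly to $b$, then
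\[
n^{-2}\log\M(nP\setminus V_n)\to\max\{\Ent(h): h\text{ admissible},\ h|_{\partial P}=b\}.
\]
\end{prop}

\begin{prop}\cite{HL}\label{hl}
All zeros of the matching polynomial $\sum_N\M_N(R)z^N$ are purely imaginary. In particular, $\M_{N-2}(R)/\M_N(R)$ is nondecreasing over those $N$ for which $\M_N(R)>0$.
\end{prop}

We now state our four results. The first is a maximum principle, valid for every region.

\begin{theo}\label{maxprinciple}
For every region $R$ and every set $U$ of its unit triangles,
\[
\M(R\setminus U)\le \D_{|U|}(R).
\]
\end{theo}

The second concerns arbitrary polygons, tileable or not. Let $\be_{\min}$ be the minimum of $\dent$ over admissible functions, and for $\be\ge\be_{\min}$ put
\[
S(\be)=\max\{\Ent(h): h\text{ admissible},\ \dent(h)\le\be\}.
\]
From now on, $N=N(n)$ has the same parity as the number of unit triangles in $nP$. A \emph{random packing} is a uniformly random packing of $nP$ with $N$ gaps.

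\begin{theo}\label{polygons}
Let $P$ be a polygon of perimeter $L$, and let $N/n\to\be>\be_{\min}$.

{\rm(a)} Both $n^{-2}\log\M_N(nP)$ and $n^{-2}\log\D_N(nP)$ tend to $S(\be)$. The function $S$ is continuous and concave, strictly increasing up to $L/3$, and constant from there on.

{\rm(b)} If $\be<L/3$, then for large $n$ and all $d\ge2$, the expected number of gaps of a random packing at distance at least $d$ from $\partial(nP)$ is at most
\[
C\,Ln\,\frac{\log d}{d},
\]
where $C$ is an absolute constant.

{\rm(c)} If $\be>L/3$, there is $\epsilon>0$ such that, with probability tending to $1$, at least $\epsilon n$ gaps are at distance at least $n^\epsilon$ from $\partial(nP)$.
\end{theo}

Thus, below the threshold, all but an arbitrarily small fraction of the gaps lie within a bounded distance of the boundary. On average only $O(\log n)$ of them are at a distance of order $n$.

The third result solves the problem for the regular hexagon $H$ of side $1$ centered at $0$. Here $\be_{\min}=0$ and $L/3=2$. Let
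\[
f(t)={}_2F_1\left(\tfrac16,-\tfrac16;1;-t\right),
\]
and for $\tau>0$ define
\begin{equation}\label{betalambda}
\be_\tau=\frac{12}\pi\int_0^\tau\!\!\int_0^{\pi/2}\frac{f'(t)\,d\theta\,dt}{\sqrt{1+t\sin^2\theta}},\qquad
\la_\tau=\int_\tau^\infty\!\!\int_0^{\pi/2}\frac{f'(t)\,d\theta\,dt}{\sqrt{t+\sin^2\theta}},
\end{equation}
\begin{equation}\label{gamma}
\gamma_\tau(\theta)=1+|\sin3\theta|\int_0^\tau\frac{f'(t)\,dt}{\sqrt{t+\sin^23\theta}}.
\end{equation}
Let $s_\tau\in(0,1)$ solve $(1-s^6)^2=4\tau s^6$. Let $\mathcal D_\tau$ be the open unit disc with the six radial slits $\{s:s^6\in[s_\tau^6,1)\}$ removed. On $\mathcal D_\tau$ set, with the principal square root,
\begin{equation}\label{gx}
\begin{split}
g(s)&=1+\int_0^\tau f'(t)\left(1-\frac{4ts^6}{(1-s^6)^2}\right)^{-1/2}dt,\\
x(s)&=\sqrt3\,s\,\frac{g(s)-|s|^2\,\overline{g(s)}}{1-|s|^4}.
\end{split}
\end{equation}

\begin{theo}\label{hexagon}
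Let $P=H$.

{\rm(a)} The map $\tau\mapsto\be_\tau$ is an increasing bijection from $(0,\infty)$ to $(0,2)$. We have $S'(\be_\tau)=\la_\tau$, and if $N/n\to\be_\tau$, then
\[
\lim_{n\to\infty}\frac{\log\M_N(nH)}{n^2}=\frac92\log3-6\log2+\int_0^\tau\la_t\,d\be_t .
\]
For $\be\ge2$ we have $S(\be)=3\sigma(\frac13,\frac13,\frac13)$.

{\rm(b)} The map $s\mapsto x(s)$ is a homeomorphism from $\mathcal D_\tau$ onto the open convex set $\mathcal L_\tau$ with support function $\frac{\sqrt3}2\gamma_\tau$. The boundary of $\mathcal L_\tau$ consists of six strictly convex arcs and of the middle segment of length $3\sqrt3\int_0^\tau f'(t)t^{-1/2}\,dt$ of each side of $H$.

{\rm(c)} Define $p:H\to\Sigma$ on $\mathcal L_\tau$ by
\begin{equation}\label{densities}
p_j(x(s))=\frac13+\frac1\pi\arg\frac{1-\om^{j+1}s^2}{1-\om^{j+2}s^2}.
\end{equation}
In each of the six remaining corners of $H$, let $p_j=1$ for the type $j$ of the lozenge that fits that corner. If $N/n\to\be_\tau$, then $p$ gives the limiting lozenge densities of a random packing $A$. That is, for every continuous $\phi:H\to\mathbb R^3$,
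\[
n^{-2}\phi(A)\to\int_H\phi\cdot p\,dA\quad\text{in probability},
\]
where $\phi(A)$ is the sum of $\phi_j(y/n)$ over the lozenges of $A$, with $j$ the type and $y$ the center of the lozenge.
\end{theo}

The set $\mathcal L_\tau$ grows from the inscribed disc at $\tau=0$ to the whole hexagon at $\tau=\infty$. It therefore takes asymptotically $2n$ gaps to melt the frozen corners.

The last result is spectral. Let $z_1\le z_2\le\cdots$ be the absolute values of the zeros of the matching polynomial of $nP$. Let $e_1\le e_2\le\cdots$ be the absolute values of the adjacency eigenvalues of its dual graph. The nonzero $e_i$ are the nonzero singular values of the Kasteleyn matrix, each listed twice. Propp \cite[Problem 6]{Propp} asked what this spectrum signifies, and Saldanha \cite{Sal} interpreted the coefficients of its characteristic polynomial. The small $e_i$ are also the edge state energies of a graphene flake; see \cite{WAG} for estimates in the physics literature.

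\begin{theo}\label{spectrum}
Let $P$ be a polygon, let $N/n\to\be>\be_{\min}$, and suppose that $S$ is differentiable at $\be$. Then
\[
z_N=e^{-(S'(\be)+o(1))n},\qquad e_N=e^{-(2S'(\be)+o(1))n}.
\]
In particular, for the regular hexagon and $\be=\be_\tau$, the two rates are $\la_\tau$ and $2\la_\tau$.
\end{theo}

\section{Gaps on a torus}

Our plan is to transfer the gaps of a packing to a tiling of a torus, where their cost can be estimated. The letters $c,C$ denote positive constants that may change from line to line. In this section they are absolute.

Let $W$ be a multiple of $3$, and let $\TT$ be the quotient of the triangular lattice by $W$ times its translation lattice. It is invariant under rotation by $60^\circ$. Number its rows $1,\dots,W$ from bottom to top.

\begin{prop}\label{torus}
Let $U$ be a set of unit triangles in rows $1,\dots,W/3$. Let $q_r$ be the number of down-pointing triangles of $U$ in rows $1,\dots,r-1$, minus the number of up-pointing ones in rows $1,\dots,r$. Then
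\[
\M(\TT\setminus U)\le C\,\M(\TT)\exp\Big(-\frac cW\sum_{r=1}^{W/3}q_r^2\Big).
\]
\end{prop}

\begin{proof}
We use the usual transfer matrix. In each row, label the triangles of each orientation by $\mathbb Z/W$. Do this so that the up-pointing triangle $a$ is adjacent to the down-pointing triangles $a$ and $a-1$ of its row, and to the down-pointing triangle $a$ of the row below.

For $m$-subsets $I,J$ of $\mathbb Z/W$, let $T_m(J,I)$ be the number of ways to match the up-pointing triangles $I$ to the down-pointing triangles $J$ within a row. Such a matching preserves the cyclic order. Hence $T_m$ is the $m$th exterior power of $1+Z$, where $Z$ is the cyclic shift with corner entry $(-1)^{m-1}$. It follows that $T_m$ is normal, and that its singular values are the products of $m$ of the $W$ numbers
\[
t_\alpha=2\cos(\alpha/2),\qquad -\pi<\alpha\le\pi,\quad e^{i\alpha W}=(-1)^{m-1}.
\]
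In particular
\[
\log\|T_m\|=\sum_{a=1}^m\log\Big(2\cos\frac{\pi(2a-m-1)}{2W}\Big).
\]
This is a midpoint sum for $WG(m/W)$, where $G(y)=\int_{-y/2}^{y/2}\log(2\cos\pi v)\,dv$. The error is $O(1/W)$ for $m\le3W/4$, and $O(1)$ for all $m$. The function $G$ has a unique and nondegenerate maximum $G_0$, at $y=2/3$. Therefore
\begin{equation}\label{norm}
\log\|T_m\|\le WG_0-\frac cW\Big(m-\frac{2W}3\Big)^2+\frac CW .
\end{equation}

Next we bound trace norms. For either parity of $m$, the sum of the $\|T_m^{W/3}\|_1$ is at most
\[
\prod_\alpha\big(1+t_\alpha^{W/3}\big)=\prod_\alpha\max(1,t_\alpha)^{W/3}\ \prod_\alpha\big(1+e^{-W|\log t_\alpha|/3}\big).
\]
Here $\prod_\alpha\max(1,t_\alpha)$ is one of the norms $\|T_m\|$. The last product is bounded, since $|\log t_\alpha|\ge c\,\big||\alpha|-2\pi/3\big|$. Thus
\begin{equation}\label{tracenorm}
\sum_m\|T_m^{W/3}\|_1\le Ce^{W^2G_0/3}.
\end{equation}

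We may assume that $U$ has equally many triangles of each orientation. Given a tiling of $\TT\setminus U$, let $I_r,J_r$ be the sets matched within row $r$. The triangles outside $U$ that are not matched within their rows are matched vertically. So $J_r$ and $I_{r+1}$ determine each other, and if $m=|I_W|$ then $|I_r|=m+q_r$, where $q_r=0$ for $r>W/3$.

Consequently $\M(\TT\setminus U)$ is a sum over $m$ of traces of products of the matrices $T_{m+q_r}$, separated by $0$--$1$ matrices with at most one $1$ in each row and column. The separating matrices have norm at most $1$, and they are identities between rows that contain no element of $U$. Hence
\[
\M(\TT\setminus U)\le\sum_m\|T_m^{W/3}\|_1\prod_{r=1}^{W/3}\|T_m\|\,\|T_{m+q_r}\|
\le C\exp\Big(W^2G_0-\frac cW\sum_r q_r^2\Big),
\]
by \eqref{norm}, \eqref{tracenorm} and the inequality $y^2+(y+q)^2\ge q^2/2$.

Finally, $\M(\TT)$ is the permanent of the bipartite adjacency matrix. It is therefore at least the modulus of the determinant in which the three types of edges have weights $1,e^{ia},e^{ib}$. This determinant is $\pm\prod_{z^W=w^W=1}(1+e^{ia}z+e^{ib}w)$. Averaging its logarithm over $a$ and $b$ and using Jensen's formula gives $\log\M(\TT)\ge W^2G_0$.
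\end{proof}

The transfer is done by switching along alternating paths. This classical device underlies Kuo's condensation \cite{Kuo}. It was used in \cite{KRS} to bound the number of near-perfect matchings of periodic lattices, and in \cite{XY} to prove a Simon--Lieb inequality for dimers.

\begin{prop}\label{switch}
Let $R$ be a region that embeds in $\TT$ together with its adjacent unit triangles, and let $X$ be a set of unit triangles of $R$. There is an injection $(A,B)\mapsto(A',B')$, defined on pairs of a packing $A$ of $R$ whose gaps include $X$ and a tiling $B$ of $\TT$, with the following properties.

$(i)$ $B'$ is a tiling of $\TT\setminus(X\cup Y)$, where $Y$ is a set of at most $|X|$ triangles that are not in $X$ and not covered by $A$.

$(ii)$ $A'$ is a packing of $\TT$ that covers exactly $X$, $Y$ and the triangles covered by $A$. It pairs each element of $Y$ outside $R$ with a triangle of $R$.

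$(iii)$ If all of $X$ points up, then $Y$ consists of $|X|$ down-pointing triangles.
\end{prop}

\begin{proof}
Superimpose $A$ and $B$ as matchings of the dual graph of $\TT$. The components that meet $X$ are paths beginning and ending with edges of $B$. Their inner vertices are covered by $A$, so they lie in $R$. Let $Y$ be the set of their endpoints that are not in $X$, and exchange $A$ and $B$ along these paths. The three properties follow. The same paths are the components of $A'\cup B'$ that meet $X$, so the exchange can be undone.
\end{proof}

\section{A family of limit shapes for the hexagon}

In this section we construct the maximizer for $H$, together with a dual function that will certify its optimality. We use the parametrization of Kenyon and Okounkov \cite{KO} by solutions of the complex Burgers equation. The work lies in finding the solution with the right free boundary.

For $B\in\mathbb R^3$ let
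\[
F(B)=\max_{p\in\Sigma}\,(\sigma(p)+p\cdot B).
\]
This is the Ronkin function of \cite{KOS}. It is convex and Lipschitz. It is differentiable, with gradient $p$, wherever the maximizer $p$ is unique. For a function $u$, let $\partial_ju$ be its derivative along the vector $\om^j/\sqrt3$, which joins the centers of the two halves of a lozenge of type $j$. Put $\partial u=(\partial_0u,\partial_1u,\partial_2u)$.

\begin{prop}\label{shape}
Let $\tau>0$. Then Theorem~\ref{hexagon}{\rm(b)} holds. Moreover, there are an admissible function $h$ on $H$, and a continuous function $u$ on $H$ that is $C^1$ in the interior with integrable gradient, such that:

$(i)$ $p(h)$ is the function $p$ of Theorem~\ref{hexagon}{\rm(c)}, and at each interior point it is the unique maximizer in the definition of $F(\partial u)$;

$(ii)$ $|u|\le\la_\tau$ on $H$, and $\chi u=-\la_\tau$ on the part of $\partial H$ where $\rho(h)>0$;

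$(iii)$ $\dent(h)=\be_\tau$.
\end{prop}

\begin{proof}
We use the coordinate $\xi=2x/\sqrt3$ and put $\xi_j=\re(\xi\om^{-j})$. Then $H$ is given by the inequalities $|\xi_j|\le1$.

\smallskip
\emph{Step 1: the curvature.} The hypergeometric equation and Euler's integral read
\[
(1+t)(tf')'=\frac f{36},\qquad f'(t)=\frac1{12\pi}\int_0^1v^{1/6}(1-v)^{-1/6}(1+tv)^{-5/6}\,dv .
\]
So $f'>0$, and $f'(t)=O(t^{-5/6})$ at infinity. For $0\le\theta\le\pi/3$ write $\eta=\sin3\theta$ and $\kappa=\eta(\eta^2+t)^{-1/2}$, so that $\gamma_\tau=1+\int_0^\tau f'\kappa\,dt$. Differentiation gives
\[
\kappa_{\theta\theta}=-\frac{9t\eta(3-2\eta^2+t)}{(\eta^2+t)^{5/2}}=-36\,t\,\big((1+t)\kappa_t\big)_t .
\]
Integrating by parts twice and using the equation for $f$, we obtain for $0<\theta<\pi/3$
\begin{equation}\label{curvature}
\gamma_\tau+\gamma_\tau''=\frac{f(\tau)\,\eta}{(\eta^2+\tau)^{1/2}}+\frac{18\tau(1+\tau)f'(\tau)\,\eta}{(\eta^2+\tau)^{3/2}}>0 .
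\end{equation}
The right side is $O(\tau^{-1/3})$ as $\tau\to\infty$, uniformly in $\theta$. Since $\gamma_\tau=1$ at $0$ and $\pi/3$, it follows that $\gamma_\infty(\theta)=\cos\theta+\sin\theta/\sqrt3$.

In the strip $0<\re\theta<\pi/3$ we have $\re\eta>0$, so this identity continues analytically. For $\im\theta\ge0$ it gives a second formula for $g$:
\begin{equation}\label{second}
g(e^{i\theta})=\cos\theta+\frac{\sin\theta}{\sqrt3}-\eta\int_\tau^\infty\frac{f'(t)\,dt}{\sqrt{\eta^2+t}} .
\end{equation}
The right side is holomorphic near the closed interval $[0,\pi/3]$, on which it equals $\gamma_\tau$.

\smallskip
\emph{Step 2: the homeomorphism.} By \eqref{gx},
\[
\xi(s)=2s\left(\frac{\re g(s)}{1+|s|^2}+i\,\frac{\im g(s)}{1-|s|^2}\right).
\]
This map commutes with conjugation and with rotation by $\pi/3$. Let $\overline{\mathcal D}_\tau$ be the closure of the slit disc, with the two banks of each slit distinguished. By \eqref{second}, $\xi$ extends continuously to $\overline{\mathcal D}_\tau$. (At the tip of a slit the singularity of the integrand is uniformly integrable.)

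On the arc $0\le\theta\le\pi/3$ of the unit circle we get $\xi=e^{i\theta}(\gamma_\tau+i\gamma_\tau')$. By \eqref{curvature} this is a strictly convex arc with support function $\gamma_\tau$. On the upper bank of the positive slit, put $\theta=i\delta$ in \eqref{second}. Then $\re g=\cosh\delta$, and hence
\[
\re\xi=1,\qquad \im\xi=\frac1{\sqrt3}-\frac{\sinh3\delta}{\sinh\delta}\int_\tau^\infty\frac{f'(t)\,dt}{\sqrt{t-\sinh^23\delta}} .
\]
The imaginary part is strictly decreasing in $\delta$. At $\delta=0$ it equals
\[
\gamma_\tau'(0+)=3\int_0^\tau f'(t)t^{-1/2}\,dt<\frac1{\sqrt3}.
\]
At the tip it vanishes, since $g$ is real there. So $\xi$ maps the boundary of $\overline{\mathcal D}_\tau$ bijectively and counterclockwise onto the convex curve described in Theorem~\ref{hexagon}(b).

For a fixed point $\xi$, consider the holomorphic function
\begin{equation}\label{Q}
Q_\xi(s)=2sg(s)-\xi-s^2\bar\xi=(\xi(s)-\xi)+s^2\,\overline{(\xi(s)-\xi)} .
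\end{equation}
Since $|s|<1$, it has the same zeros as $\xi(s)-\xi$, and the same winding number along any contour avoiding them. Apply the argument principle on contours close to the boundary. It shows that $Q_\xi$ has exactly one zero in $\mathcal D_\tau$, a simple one, if $\xi$ is inside the curve, and none if $\xi$ is outside. By Hurwitz's theorem it has none if $\xi$ is on the curve. Thus $x(s)$ is a continuous bijection, hence a homeomorphism, from $\overline{\mathcal D}_\tau$ onto $\overline{\mathcal L}_\tau$. Its inverse $s(x)$ is smooth on $\mathcal L_\tau$. This proves Theorem~\ref{hexagon}(b).

\smallskip
\emph{Step 3: the functions $u$ and $h$.} We first extend $s(x)$ to the corners. Let $x$ be in the open corner between the directions $0$ and $\pi/3$. The two tangent lines to $\mathcal L_\tau$ through $x$ correspond to two simple zeros of $\re(\xi e^{-i\theta})-\gamma_\tau(\theta)$ in $(0,\pi/3)$. Let $\theta$ be the smaller one, and put $s(x)=e^{i\theta}$. Define $s(x)$ in the other corners by rotation. Now $s(x)$ is continuous in the interior of $H$ and smooth off the six arcs, and $Q_\xi(s(x))=0$ throughout.

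Let $l_j=\log(1-\om^js^2)$. With $s=s(x)$, define real functions $u$ and $h$ by
\begin{equation}\label{Phi}
\Phi=u+i\pi h=\sum_j\xi_jl_j+6\int_0^s\frac{v^2g(v)}{1-v^6}\,dv .
\end{equation}
At fixed $\xi$, the derivative of the right side in $s$ is $3sQ_\xi(s)/(1-s^6)=0$. Therefore $d\Phi=\sum_jl_j\,d\xi_j$, and $\Phi$ is $C^1$ in the interior of $H$. It changes sign under rotation by $\pi/3$. Its derivative in the direction $i\om^j$ is $l_{j+1}-l_{j+2}$, and
\begin{equation}\label{gradients}
p_j(h)=\frac13+\frac1\pi\im(l_{j+1}-l_{j+2}),\qquad \partial_ju=\re l_j-\frac13\sum_k\re l_k .
\end{equation}

The three numbers $\om^j(1-\om^js^2)$ sum to zero. For $|s|<1$ they are the sides of a positively oriented triangle, and by \eqref{gradients} the angle opposite side $j$ is $\pi p_j(h)$. Since $\partial\sigma/\partial p_j=-\log(2\sin\pi p_j)$, the law of sines says that $p(h)$ is a critical point of $\sigma(p)+p\cdot\partial u$ on $\Sigma$. By strict concavity it is the unique maximizer.

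In the corner considered above, $\im l_j=\theta+\pi j/3-\pi/2$, so $p(h)=(0,1,0)$. This is a maximizer by continuity in $s$. Here the triangle is degenerate, and
\begin{equation}\label{degenerate}
\re l_1>\max(\re l_0,\re l_2).
\end{equation}
A second maximizer would give a segment of maximizers. Strict concavity keeps such a segment out of the interior of $\Sigma$. Inequality \eqref{degenerate} keeps it off the edges, where $\sigma=0$. This proves $(i)$, and shows that $h$ is admissible.

By \eqref{second} and its conjugate, $|g(s)-1|\le C|s-1|$ near $s=1$, where now $C$ depends on $\tau$. The equation $Q_\xi(s)=0$ then gives $1-\re\xi\le C|s-1|$. By symmetry,
\[
|\nabla\Phi(x)|\le C\big(1+|\log\operatorname{dist}(x,\partial H)|\big).
\]
Hence $\nabla\Phi\in L^3(H)$, and $\Phi$ extends continuously to $H$ by Morrey's inequality.

\smallskip
\emph{Step 4: the boundary values.} On the middle segment of the side $\xi_0=1$, the parameter $s$ is real. The tangential derivative $\re(l_1-l_2)$ of $u$ therefore vanishes, and $u$ equals a constant $-\la$ there. At the midpoint of the side, $\Phi$ is real, so $h=0$.

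Let $y>0$ be the value of $\im x$ at the end of this segment. To evaluate $\Phi$ there, insert \eqref{gx} into \eqref{Phi} and let $s\to1$ along the upper bank. The term $1$ of $g$ contributes $\log\frac{1+s^3}{1-s^3}$, and $l_1=\bar l_2\to\frac12\log3-\frac{i\pi}6$. In the remaining integral substitute $w=(v^{-3}-v^3)/2$. The result is
\[
\Phi=\log\frac4{3\sqrt3}-\frac{i\pi y}3+\int_0^\tau f'(t)\big(J_1(t)+iJ_2(t)\big)\,dt,
\]
where
\begin{align*}
J_1(t)&=\int_{\sqrt t}^\infty\frac{dw}{\sqrt{(1+w^2)(w^2-t)}}=\int_0^{\pi/2}\frac{d\theta}{\sqrt{t+\sin^2\theta}},\\
J_2(t)&=\int_0^{\sqrt t}\frac{dw}{\sqrt{(1+w^2)(t-w^2)}}=\int_0^{\pi/2}\frac{d\theta}{\sqrt{1+t\sin^2\theta}}.
\end{align*}
The last equalities use $w^2=(t+\sin^2\theta)/\cos^2\theta$ and $w=\sqrt t\sin\theta$, respectively.

Taking imaginary parts, the integral of $\rho(h)$ over half of the segment is $h+y/3=\frac1\pi\int_0^\tau f'J_2\,dt$. There are twelve such halves. On the rest of $\partial H$ we have $\rho(h)=0$, as the value of $p(h)$ in the corners shows. This proves $(iii)$.

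Taking real parts gives $\la=\log(3\sqrt3/4)-\int_0^\tau f'J_1\,dt$. On the other hand $u(0)=0$, and $0\le s\le s_\tau$ between the center and the midpoint of the side. So \eqref{gradients} gives $\la=O(s_\tau^2)$, which tends to $0$ as $\tau\to\infty$. Hence $\int_0^\infty f'J_1\,dt=\log(3\sqrt3/4)$, and $\la=\la_\tau$. By rotation, $\chi u=-\la_\tau$ on all six middle segments.

In the corner considered above, the derivatives of $u$ in the counterclockwise directions of the two sides are $\re(l_1-l_2)$ and $\re(l_1-l_0)$. Both are positive by \eqref{degenerate}. So $u$ is monotone along $\partial H$ between consecutive middle segments, and $|u|\le\la_\tau$ on $\partial H$. By \eqref{gradients}, the only interior critical point of $u$ is the center, where the triangle is equilateral and $u=0$. This proves $(ii)$.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{maxprinciple}]
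Choose $W$ so large that $R$ and its adjacent triangles embed in rows $1,\dots,W/3$ of $\TT$. Apply Proposition~\ref{switch} with $X=U$ to the tilings $A$ of $R\setminus U$. Then $Y$ lies outside $R$. The lozenges of $A'$ that cover $Y$ determine a set $V$ of at most $|U|$ dents, and the other lozenges of $A'$ tile $R\setminus V$. Also $V$ determines $Y$. By Proposition~\ref{torus} there are at most $C\M(\TT)$ possibilities for $B'$. Hence $\M(R\setminus U)\le C\D_{|U|}(R)$.

To remove the constant, run the same argument for the union of $k$ distant translates of $(R,U)$. Each path stays in one translate, except possibly for its last vertex. So each translate receives at most $|U|$ dents, and $\M(R\setminus U)^k\le C\D_{|U|}(R)^k$. Now let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{polygons}]
(a) Admissible functions modulo constants form a compact convex set. On it $\dent$ is continuous and affine, while $\Ent$ is concave and upper semicontinuous. So $S$ is well defined, nondecreasing, concave and continuous. Only constants maximize $\Ent$ without constraint, and they have $\dent=L/3$. Together with concavity, this gives the assertions about $S$.

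There are at most $2^{Ln}$ sets of dents. Choose one that gives the largest term of $\D_N(nP)$, and pass to a subsequence along which the boundary heights converge. Proposition~\ref{ckp} gives $\limsup n^{-2}\log\D_N(nP)\le S(\be)$. There are only $n^{O(n)}$ sets of $N$ gaps, so by Theorem~\ref{maxprinciple} the same bound holds for $\M_N(nP)$.

Conversely, let $\be_{\min}\le\be'<\be$, and let $h$ attain $S(\be')$. Assign to the lattice vertices $v$ classes $a(v)\in\frac13\mathbb Z/\mathbb Z$ with $a(v+i\om^j)=a(v)-1/3$. Let $h_n(v)$ be the largest number in the class $a(v)$ that is at most $nh(v/n)$. Admissibility implies that $h_n(v+i\om^j)-h_n(v)+1/3$ is a nonnegative integer. These integers sum to $1$ around each unit triangle, so $h_n$ is a height function.

Its set of dents $V$ has size $n\dent(h)+O(1)$, which is at most $N$ for large $n$. By Proposition~\ref{ckp}, $\log\M(nP\setminus V)\ge n^2S(\be')-o(n^2)$. Deleting $(N-|V|)/2$ lozenges from each tiling gives packings with $N$ gaps, and each packing arises at most $3^N$ times. Letting $\be'\to\be$ proves both lower bounds.

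\smallskip
(b) Write $\M_N=\M_N(nP)$ and $\vartheta=\M_{N-2}/\M_N$. Choose $\be<\be_1<\be_2<L/3$, and integers $N_1,N_2$ of the right parity with $N_i/n\to\be_i$. By Proposition~\ref{hl} and part (a), there is $c_0>0$ such that for large $n$
\begin{equation}\label{theta}
\vartheta\le(\M_{N_1}/\M_{N_2})^{2/(N_2-N_1)}\le e^{-c_0n},\qquad \M_{N-2a}\le\vartheta^a\M_N\quad(a\ge0).
\end{equation}

Let $\Delta\subset nP$ be an up-pointing lattice triangle of side $4\ell$, and let $\Delta'$ be the concentric one of side $\ell$. Thus $\ell$ rows separate $\Delta'$ from each side of $\Delta$. We claim that the expected number of up-pointing gaps in $\Delta'$ is at most $C\log(2\ell)$.

Fix a set $X$ of $k$ up-pointing unit triangles in $\Delta'$, and take $W=15\ell$. Given a packing of $nP$ with $N$ gaps that include $X$, apply Proposition~\ref{switch} to those of its lozenges that lie in $\Delta$. The resulting set $Y$ consists of $k$ down-pointing triangles. Suppose that $a=a(Y)$ of them lie in $\Delta$. All neighbors of a down-pointing triangle of $\Delta$ lie in $\Delta$, so these $a$ triangles were gaps of the original packing.

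Now delete from $A'$ the $k-a$ lozenges that protrude from $\Delta$, and restore the original lozenges that were not contained in $\Delta$. No overlap occurs, because no up-pointing triangle of a restored lozenge lies on a switched path. We obtain a packing of $nP$ with $N-2a$ gaps. Together with $X$, $Y$ and $B'$, it determines the original pair, since each triangle of $Y$ outside $\Delta$ has just one neighbor in $\Delta$. By \eqref{theta},
\begin{equation}\label{local}
\mathbb P(\text{all of $X$ are gaps})\le\sum_Y\vartheta^{a(Y)}\,\frac{\M(\TT\setminus(X\cup Y))}{\M(\TT)} .
\end{equation}

If $a(Y)\ge k/2$, the summand is at most $C\vartheta^{k/2}$ by Proposition~\ref{torus}. Otherwise at least $k/6$ elements of $Y$ lie just outside a single side of $\Delta$. Rotate the torus so that this is the bottom side, and let row $1$ be the row just below it. Then $q_r\ge k/6$ for $2\le r\le\ell+1$, so the summand is at most $Ce^{-ck^2}$.

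There are at most $(20\ell^4)^k$ pairs $(X,Y)$. The probability that $\Delta'$ contains at least $k$ up-pointing gaps is therefore at most
\[
C(20\ell^4)^k\big(\vartheta^{k/2}+e^{-ck^2}\big).
\]
Since $\ell\le Ln$, \eqref{theta} gives $20\ell^4\vartheta^{1/2}\le1/2$ for large $n$. Also $20\ell^4e^{-ck}\le1/2$ for $k\ge C\log(2\ell)$. Summing over $k$ proves the claim. Down-pointing gaps are treated by symmetry.

Let $20\le d\le Ln$ and $\ell=\lfloor d/10\rfloor$. The unit triangles of either orientation at distance between $d$ and $2d$ from $\partial(nP)$ can be covered by $O(Ln/d)$ triangles $\Delta'$ of that orientation, each with $\Delta\subset nP$. The expected number of gaps among them is thus $O(Ln\log d/d)$. Summing over $d,2d,4d,\dots$ proves (b) for $d\ge20$. For smaller $d$ use $N\le Ln$.

\smallskip
(c) Let $V$ maximize $\M(nP\setminus V)$ among all sets of dents, and call the maximum $M^*$. By (a) and Proposition~\ref{ckp}, every limit of the rescaled boundary heights of $V$ is constant. Hence $|V|/n\to L/3$. Delete any $j=(N-|V|)/2$ lozenges from any tiling of $nP\setminus V$. Each packing arises at most $3^j$ times, so
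\[
\M_N(nP)\ge 3^{-j}\binom{\lfloor cn^2\rfloor}{j}M^*\ge n^{(\be-L/3)n/2-o(n)}M^* .
\]
On the other hand, only $O(n^{1+\epsilon})$ unit triangles are within distance $n^\epsilon$ of the boundary. So at most $n^{(\be+1)\epsilon n+o(n)}$ sets of $N$ gaps have fewer than $\epsilon n$ elements outside this layer. By Theorem~\ref{maxprinciple}, each of them contributes at most $2^{Ln}M^*$ packings. It suffices to choose $\epsilon$ with $(\be+1)\epsilon<(\be-L/3)/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hexagon}]
Part (b) is contained in Proposition~\ref{shape}. Let $N/n\to\be>0$, and let $A$ run over the packings of $nH$ with $N$ gaps. We first show that for every continuous $b:H\to\mathbb R^3$,
\begin{equation}\label{free}
\limsup n^{-2}\log\sum_Ae^{b(A)}\le\int_HF(b)\,dA .
\end{equation}

For $B\in\mathbb R^3$, let $Z_k(B)$ be the total weight of all tilings of a rhombus of side $k$ with all possible sets of dents, where a lozenge of type $j$ has weight $e^{B_j}$. A tiling with rescaled height function $\tilde h$ has $k^2\int p_j(\tilde h)\,dA+O(k)$ lozenges of type $j$. This integral depends only on the boundary values of $\tilde h$. The compactness argument in the proof of Theorem~\ref{polygons}(a) therefore gives $\limsup k^{-2}\log Z_k(B)\le F(B)$. The bound is locally uniform in $B$, because these functions are uniformly Lipschitz.

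Now fix $k$ and cut the plane into such rhombi. There are $n^{O(n)}$ choices for the gaps. The $O(n)$ rhombi that contain a gap or meet $\partial(nH)$ contribute a factor $e^{O(n)}$. On every other rhombus in $nH$, the packing induces a tiling with dents. The lozenges that cross between rhombi change $b(A)$ by $O(n^2/k)$. Multiplying over the rhombi, and letting first $n$ and then $k$ tend to infinity, gives \eqref{free}.

Next let $v\in C^1(H)$. Evaluate it at the centers of the unit triangles of $nH$, divided by $n$. Up to an error $o(n^2)$, the quantity $(\partial v)(A)$ is $n$ times the sum of $v$ over the covered down-pointing triangles, minus $n$ times its sum over the covered up-pointing ones. Summing differences over all interior edges with weight $1/3$, and using $\sum_j\partial_jv=0$, we find that the sums over all unit triangles satisfy
\[
\sum_{\text{up}}v-\sum_{\text{down}}v=\frac n3\int_{\partial H}\chi v+o(n).
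\]
The gaps change this difference by at most $N\max|v|$. Hence, uniformly in $A$,
\[
n^{-2}(\partial v)(A)+\frac13\int_{\partial H}\chi v+\be\max|v|\ge-o(1).
\]
Combine this with \eqref{free} for $b=\partial v+t\phi$, where $t$ is real. Take $v(x)=u((1-\delta)x)$ with $u$ from Proposition~\ref{shape}, and let $\delta\to0$. We obtain
\begin{equation}\label{upper}
\limsup n^{-2}\log\sum_Ae^{t\phi(A)}\le\int_HF(\partial u+t\phi)\,dA+\frac13\int_{\partial H}\chi u+\be\la_\tau .
\end{equation}

By Green's formula,
\[
\int_Hp(h)\cdot\partial u\,dA=\int_Hdu\wedge dh=\int_{\partial H}\chi u\,\big(\rho(h)-\tfrac13\big).
\]
So by Proposition~\ref{shape}, the right side of \eqref{upper} at $t=0$ equals $\Ent(h)+\la_\tau(\be-\be_\tau)$. The left side is then $S(\be)$. Since also $\Ent(h)\le S(\be_\tau)$, we conclude that $\Ent(h)=S(\be_\tau)$ and
\begin{equation}\label{tangent}
S(\be)\le S(\be_\tau)+\la_\tau(\be-\be_\tau)\qquad\text{for all }\be>0 .
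\end{equation}

As $\la_\tau>0$ and $S$ is constant on $[2,\infty)$, this forces $\be_\tau\le2$. Taking $\be=2$ and letting $\tau\to\infty$ shows that $S(\be_\tau)\to S(2)$, so $\be_\tau\to2$. By \eqref{betalambda}, $\be_\tau$ increases continuously and strictly from $0$, so it is a bijection onto $(0,2)$. The supporting slopes $\la_\tau$ in \eqref{tangent} vary continuously, and hence $S'(\be_\tau)=\la_\tau$. The value $S(0)$ is given by \eqref{macmahon} and Proposition~\ref{ckp}, and $S(2)$ is the entropy of a constant function. This proves (a).

Finally let $\be=\be_\tau$. By Proposition~\ref{shape}$(i)$ and dominated convergence, the right side of \eqref{upper} is $S(\be_\tau)+t\int_H\phi\cdot p\,dA+o(t)$ as $t\to0$. Therefore
\[
\limsup n^{-2}\log\mathbb E\,e^{t\phi(A)}\le t\int_H\phi\cdot p\,dA+o(t).
\]
Markov's inequality, applied with small $t$ of each sign, proves (c).
\end{proof}

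\begin{proof}[Proof of Theorem~\ref{spectrum}]
By Proposition~\ref{hl}, the matching polynomial is a power of $z$ times a product of factors $z^2+a^2$ with $a$ real. So $\M_N(nP)$ is a sum of $n^{O(n)}$ nonnegative terms, the largest of which is $\prod_{i>N}z_i$. By Theorem~\ref{polygons}(a),
\begin{equation}\label{zeros}
\sum_{i>N}\log z_i=n^2S(\be)+o(n^2).
\end{equation}

Let $\mathcal A$ be the adjacency matrix of the dual graph. The polynomial $\det(z+i\mathcal A)$ factors in the same way, so its coefficient $c_N$ of $z^N$ is within a factor $n^{O(n)}$ of $\prod_{i>N}e_i$. Expansion in principal minors gives $c_N=\sum_U(\det K_U)^2$. Here $K_U$ is the bipartite adjacency matrix of $nP\setminus U$, and $U$ runs over the sets of size $N$ for which $K_U$ is square. Since $|\det K_U|\le\M(nP\setminus U)$, we get $c_N\le\M_N(nP)^2$.

If $V$ is a set of dents, all bounded faces of the dual graph of $nP\setminus V$ are hexagons. So $|\det K_V|=\M(nP\setminus V)$ by Kasteleyn's theorem (see \cite[Lecture 2]{Gor}). Let $V$ give the largest term of $\D_N(nP)$. As $e_i\le3$,
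\[
\M(nP\setminus V)^2\le c_{|V|}\le n^{O(n)}\prod_{i>|V|}e_i\le n^{O(n)}\prod_{i>N}e_i .
\]
By Theorem~\ref{polygons}(a) the upper and lower bounds agree to leading order, so
\begin{equation}\label{eigen}
\sum_{i>N}\log e_i=2n^2S(\be)+o(n^2).
\end{equation}

Apply \eqref{zeros} at $\be-\delta$, $\be$ and $\be+\delta$. Since the $z_i$ are nondecreasing, every limit point of $-n^{-1}\log z_N$ lies between $(S(\be+\delta)-S(\be))/\delta$ and $(S(\be)-S(\be-\delta))/\delta$. Letting $\delta\to0$ proves the first formula. The second follows from \eqref{eigen} in the same way.
\end{proof}

\section{Concluding remarks and open problems}

We have shown that, when the number of gaps is proportional to the perimeter, the monomer--dimer problem on a polygon reduces at leading order to the enumeration of tilings with dents. We solved the resulting variational problem explicitly only for the regular hexagon. It would be interesting to do so for the general hexagons of \cite{CF}, where the symmetry used in Section~4 is not available.

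Two finer questions also remain. Theorem~\ref{hexagon}(c) describes the frozen corners only through their limiting densities. Are they free of all defects, away from their boundaries, with probability tending to $1$? Theorem~\ref{polygons}(b) allows $O(\log n)$ gaps at distance of order $n$ from the boundary. We expect that for the regular hexagon with $\be<2$ there are typically none.

\end{document}
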